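\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sT}{\mathsf T}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\begin{document}

\title[Long-time tails]{Long-time tails in a three-dimensional incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

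\begin{abstract}
We study the three-dimensional incompressible Navier--Stokes equation with thermal noise and a fixed short-distance cutoff, in equilibrium, together with a particle carried by the flow. We prove that the velocity autocorrelation of the particle is asymptotic to $2[4\pi(\nu+D)t]^{-3/2}$, and the autocorrelation of the shear stress to $\frac7{15}(8\pi\nu t)^{-3/2}$. Here $\nu$ and $D$ are the Green--Kubo viscosity and self-diffusion coefficient of the nonlinear system. The asymptotics hold pointwise in time and for any strength of the nonlinearity. This establishes, for this model, the Alder--Wainwright long-time tails with the amplitudes predicted by mode coupling theory.
\end{abstract}

\maketitle

\section{Introduction}

The Green--Kubo formulas express the transport coefficients of a fluid as time integrals of equilibrium correlation functions. The Boltzmann equation suggests that these functions decay exponentially. Alder and Wainwright \cite{AW} found instead, by simulation, that the velocity autocorrelation of a tagged particle decays as a power of time, $t^{-3/2}$ in three dimensions. They traced this \emph{long-time tail} to the conservation of momentum. At time $t$ the initial momentum of the particle is shared by a region of diameter $\sqrt t$, and the particle is still inside that region.

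Mode coupling and kinetic arguments \cite{EHL,DC}, reviewed in \cite{PR}, made the prediction precise. Let $Z(t)$ be the velocity autocorrelation and $G(t)$ the autocorrelation of the total shear stress per unit volume. For an incompressible fluid of unit density and temperature one expects that
\begin{equation}\label{pred}
Z(t)\sim\frac{2}{[4\pi(\nu+D)t]^{3/2}},\qquad
G(t)\sim\frac{7}{15\,(8\pi\nu t)^{3/2}} .
\end{equation}
The microscopic dynamics should enter only through the true viscosity $\nu$ and self-diffusion coefficient $D$, which are in turn given by the integrals of $G$ and $Z$. The standard nonlinear model for this question is the Navier--Stokes equation with thermal noise. Its tails were computed by a formal renormalization group analysis in \cite{FNS}.

The closest mathematical results that we know of are of three kinds. For a body in a \emph{linearized} fluid the tail can be calculated explicitly \cite{HM}. For nonlinear, nonreversible systems in dimension $d\ge3$ one can define the transport coefficients, as limits of Laplace transforms, and prove diffusive scaling limits. This has been done for lattice gases \cite{EMY,LY}, for tagged particles \cite{SVY,KO03}, and for the stochastic Burgers and Navier--Stokes equations \cite{CGT,JP,KRYZ}, but it does not give the decay of the correlations. Finally, for \emph{reversible} conservative lattice gases the $t^{-d/2}$ relaxation of local observables is known with its constant \cite{JLQY,GY}. Those models have no convection, which is the origin of \eqref{pred}. To our knowledge \eqref{pred} has not been proved for any nonlinear model of a fluid.

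In this article we prove both relations \eqref{pred} for the fluctuating Navier--Stokes equation with a fixed cutoff, see Theorem \ref{main}. Two features of the result should be stressed:
\begin{enumerate}
\item it is not perturbative. The bare viscosity is an arbitrary positive number, and the tagged particle has no diffusivity of its own;
\item it concerns the correlation functions at each large time, and not only their time averages or Laplace transforms.
\end{enumerate}

Our argument has a parallel in the method by which Komorowski and Olla \cite{KO} treat a noisy harmonic chain with zero speed of sound. In that chain the long waves of momentum evolve on the diffusive scale. They split the Laplace transform of the Wigner function into a part spread over all wave numbers and a part concentrated on the macroscopic ones, and identify the latter from the macroscopic equation for the momentum. An incompressible fluid has no sound either. Its total stress is an integral of the Wigner function of the velocity field, and the velocity of the tagged particle is a similar bilinear expression in the field and the density of the particle. We prove a splitting of the same type, in which the concentrated part is the tail. There are two new difficulties:
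\begin{enumerate}
\item the evolution of the Wigner function is not closed, but involves polynomials of all degrees;
\item the macroscopic modes carry only a fraction $t^{-3/2}$ of the variance. We must show that the other modes leak even less than this into long waves, and a scaling limit cannot detect such an amount.
\end{enumerate}

We deal with the first one by the graded sector estimates and correctors of \cite{LY,SVY,CGT}. For the second one we prove an energy inequality with a spatial weight, uniform in the degree (Theorem \ref{weighted}). Its lower order term is then absorbed with the help of the correctors (Theorem \ref{corr}). The general plan of combining an energy inequality with homogenization goes back to \cite{AL}, and spatial localization is also used in \cite{JLQY,GY}.

The results are stated in Section \ref{sec-res} and reduced in Section \ref{sec-chaos} to a statement about the semigroup, Theorem \ref{semi}. This is derived in Section \ref{sec-main} from Theorems \ref{weighted} and \ref{corr}, whose proofs occupy Sections \ref{sec-w} and \ref{sec-c}.

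\section{The dynamics}

\subsection{The fluid and the tagged particle}

Fix $\nu_0>0$ and a real radial function $\rho$ on $\R^3$. We assume that its Fourier transform $\hat\rho$ is smooth and supported in the unit ball, and that $\hat\rho(0)=1$. Write $u_\rho:=\rho*u$. Let $\Pi$ be the Leray projection, with symbol $\Pi(k)=I-k\otimes k/|k|^2$ and $\Pi(0)=0$. On the torus $(\R/\Lambda\Z)^3$, $\Lambda\ge1$, the velocity field $u=\Pi u$ solves
\begin{equation}\label{ns}
du=\big\{\nu_0\Delta u-\Pi\,\rho*\operatorname{div}(u_\rho\otimes u_\rho)\big\}dt+(-2\nu_0\Delta)^{1/2}\Pi\,dW,
\end{equation}
where $W$ is a cylindrical Wiener process. The tagged particle follows the flow:
\begin{equation}\label{tracer}
\dot X(t)=u_\rho(t,X(t)),\qquad X(0)=0 .
\end{equation}
The units are such that the density, the temperature and the cutoff length equal one. Thus $1/\nu_0$ measures the strength of the nonlinearity.

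The Fourier modes with $|k|>1$ influence neither the other modes nor the particle. We discard them, so \eqref{ns} is a finite system of stochastic differential equations. The field seen from the particle, $\eta(t,x):=u(t,X(t)+x)$, solves \eqref{ns} with another Wiener process and the additional drift $(\eta_\rho(0)\cdot\nabla)\eta$.

\subsection{Equilibrium correlation functions}

Both quadratic drifts preserve the $L^2$ norm and, by incompressibility, the Lebesgue measure. Hence $u$ and $\eta$ are defined for all times and both leave invariant the divergence-free white noise, that is, the centered Gaussian measure with covariance $\Pi$. We start from this measure and let
\begin{equation}\label{corrf}
\begin{split}
Z_\Lambda(t)&:=\E\big[\dot X(t)\cdot\dot X(0)\big],\\
G_\Lambda(t)&:=\int\E\big[(u^1_\rho u^2_\rho)(t,x)\,(u^1_\rho u^2_\rho)(0,0)\big]dx .
\end{split}
\end{equation}

\section{Formulation of the main results}\label{sec-res}

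The first statement defines the transport coefficients.

\begin{thm}\label{gk}
For every $t\ge0$ the limits $Z(t):=\lim_{\Lambda\to\infty}Z_\Lambda(t)$ and $G(t):=\lim_{\Lambda\to\infty}G_\Lambda(t)$ exist. The Green--Kubo integrals
\begin{equation}\label{gkf}
D:=\frac13\int_0^\infty Z(t)dt,\qquad \nu:=\nu_0+\int_0^\infty G(t)dt
\end{equation}
converge absolutely, and $D>0$, $\nu>\nu_0$.
\end{thm}

Our main result identifies the decay of the integrands.

\begin{thm}\label{main}
For every $\nu_0>0$,
\begin{equation}\label{tails}
\begin{split}
\lim_{t\to\infty}t^{3/2}Z(t)&=\frac{2}{[4\pi(\nu+D)]^{3/2}},\\
\lim_{t\to\infty}t^{3/2}G(t)&=\frac{7}{15\,(8\pi\nu)^{3/2}} .
\end{split}
\end{equation}
\end{thm}

\begin{remark}
Since $\E|X(t)|^2=2\int_0^t(t-s)Z_\Lambda(s)ds$, the theorem gives the first correction to diffusion:
\[
\lim_{\Lambda\to\infty}\E|X(t)|^2=6Dt-\frac{2\sqrt t}{[\pi(\nu+D)]^{3/2}}+o(\sqrt t).
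\]
\end{remark}

\begin{remark}
The proof uses the noise and the Gaussian form of the equilibrium measure, so it does not apply to deterministic hard spheres. For a compressible fluid the predicted tail of $G$ has a further term, due to sound waves \cite{EHL}, which is absent here.
\end{remark}

\section{Some basic notation}

We write $\lb x\rb:=(1+|x|^2)^{1/2}$ and $\hat h(k):=\int e^{-ik\cdot x}h(x)dx$. Each integration over a wave vector includes the factor $(2\pi)^{-3}$. Repeated vector indices $a,b,c,e$ are summed. Unless stated otherwise, constants $C$ depend only on $\nu_0$, $\rho$ and the parameters shown as subscripts.

On $\R^3$ we have the Hardy and Sobolev inequalities
\begin{equation}\label{HS}
\begin{gathered}
\big\||x-x_0|^{-1}h\big\|_{L^2}\le2\|\nabla h\|_{L^2},\qquad
\|h\|_{L^6}\le C\|\nabla h\|_{L^2},\\
\|h\|_{L^{12/5}}\le C\|h\|_{L^2}^{3/4}\|\nabla h\|_{L^2}^{1/4}.
\end{gathered}
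\end{equation}
Let $\mu(k)$ be homogeneous of degree zero and smooth for $k\ne0$. Hardy's inequality gives $\|\nabla(\mu\hat h)\|_{L^2}\le C_\mu\|\nabla\hat h\|_{L^2}$. By this and duality, the operator with symbol $\mu$ is bounded on the spaces
\begin{equation}\label{CZ}
L^2\big((c_1+c_2|x-x_0|^2)^{\pm1}dx\big),
\end{equation}
uniformly in $c_1,c_2>0$ and $x_0$.

Finally, $K$ denotes the matrix kernel with $\hat K=\hat\rho\,\Pi$. It satisfies
\begin{equation}\label{Kdecay}
|K(x)|\le C\lb x\rb^{-3}.
\end{equation}

\section{The chaos expansion and its evolution}\label{sec-chaos}

We give the definitions in infinite volume. On the torus the integrals over wave vectors are replaced by Riemann sums.

\subsection{The spaces of observables}

For $n\ge1$ let $\cF_n$ be the space of symmetric, square integrable kernels $f(x_1,\dots,x_n)\in(\R^3)^{\otimes n}$ that are divergence-free in each variable, and such that $\hat f$ vanishes unless all $|k_i|\le1$. We identify $f$ isometrically with the Wick polynomial $(n!)^{-1/2}{:}u^{\otimes n}{:}(f)$, and write $\diamond$ for the Wick product.

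For $n\ge2$ let $\cG_n$ be the analogous space of translation invariant kernels. Their norm is computed by fixing any one of the variables at the origin and integrating over the others. Their Fourier transforms live on the hyperplane $\sum k_i=0$. They represent extensive observables, and the squared norm is the variance per unit volume. We put $\cF:=\bigoplus_{n\ge1}\cF_n$ and $\cG:=\bigoplus_{n\ge2}\cG_n$.

In both spaces $f_n$ is the component of degree $n$, $f_{\le n}:=\sum_{j\le n}f_j$, and $\cN f_n:=nf_n$. We let
\[
\nabla:=(\nabla_1,\dots,\nabla_n),\quad \Delta:=\sum_i\Delta_i,\quad \sT:=-\sum_i\nabla_i,\quad E:=\sum_i|k_i|^2,
\]
and $\|f\|_{-1}:=\|E^{-1/2}\hat f\|$. The last norm is dual to $\|\nabla f\|$.

An element of $\cF$ is called \emph{regular} if it has finitely many components and their Fourier transforms are bounded, and continuous outside $\bigcup_i\{k_i=0\}$. If $\chi$ is regular and $\chi_1=0$, its restriction to $\sum k_i=0$ is an element of $\cG$. This is the integral over $z$ of the translates $\tau_z\chi$, and we denote it by the same letter. The basic examples of regular elements are
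\[
V^a:=u^a_\rho(0)\in\cF_1,\qquad \sigma^{ab}:=V^a\diamond V^b\in\cF_2 .
\]

\subsection{The generators}

The generator of $u$ is $L^\fl=\nu_0\Delta+A^\fl$, and that of $\eta$ is $L^\fl+A^\tr$ with $A^\tr=V^a\sT_a$. The operators $A^\fl$ and $A^\tr$ are antisymmetric, change the parity of the degree, and raise it by at most one. Each has therefore the form $A_+-A_+^*$, where $A_+$ raises the degree by one. Let
\begin{align*}
\Gamma g(z,Y)&:=\iint\big(K(z-x)\otimes K(z-y)\big)g(x,y,Y)\,dx\,dy,\\
\Gamma_0g(Y)&:=\int K(y)g(y,Y)\,dy,
\end{align*}
where $Y$ stands for the remaining variables. From \eqref{ns} and \eqref{tracer} we get, for $f$ of degree $n$ and $g$ of degree $n+1$,
\begin{align}
\lb g,A^\fl_+f\rb&=n\sqrt{n+1}\int(\Gamma g)^{ab}(z,Y)\cdot\partial_{z^a}(K*f)^b(z,Y)\,dz\,dY,\label{Afl}\\
\lb g,A^\tr_+f\rb&=\sqrt{n+1}\int(\Gamma_0g)^a(Y)\cdot\sT_af(Y)\,dY.\label{Atr}
\end{align}
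The convolution acts on the first variable. Because $K$ contains the Leray projection, these formulas also give the pairing of $A_+f$, or of $A_+^*g$, with a symmetric kernel that is not divergence-free.

We treat two cases at the same time:
\begin{align*}
&\text{the \emph{tracer case}:}&\cH&=\cF,&L&=L^\fl+A^\tr,&v&=V^a,&n_*&=1;\\
&\text{the \emph{stress case}:}&\cH&=\cG,&L&=L^\fl,&v&=\sigma^{12},&n_*&=2.
\end{align*}
In both we write $L=\nu_0\Delta+A_+-A_+^*$. The operator $A_+^*$ vanishes on $\cH_{n_*}$, and
\begin{equation}\label{J}
L^*=JLJ,\qquad J:=(-1)^{\cN-n_*}.
\end{equation}
Elements of $\cH_{n_*}$ are functions of one variable $x\in\R^3$, or of one wave vector $k$. In the stress case $x=x_1-x_2$, and $\cH_2$ consists of the integrals against a test function of the centered Wigner function $\hat u(k)\otimes\hat u(-k)$.

\subsection{Truncation and the infinite volume limit}

The estimates of this subsection are those of the graded sector method \cite{LY,SVY}. Since $|q|^{-2}$ is integrable on the unit ball, the Cauchy--Schwarz inequality in Fourier variables gives
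\[
\|\Gamma g\|,\ \|\Gamma_0g\|\le C\min\{\|\nabla_1g\|,\|g\|\}.
\]
By symmetry $\|\nabla_1f\|^2=\|\nabla f\|^2/n$, and also $\|\sT f\|^2\le n\|\nabla f\|^2$. Hence
\begin{equation}\label{graded}
\|A_+f\|_{-1}\le C\sqrt n\,\|\nabla f\|,\qquad\|A_+f\|\le Cn\|\nabla f\|,\qquad f\in\cH_n .
\end{equation}
Let $L_mf:=(Lf)_{\le m}$ for $f\in\cH_{\le m}$. This is a bounded operator and $\lb f,L_mf\rb=-\nu_0\|\nabla f\|^2$. For $\la=0$ the inverse $(\la-L_m)^{-1}$ is defined by the Lax--Milgram theorem, with values in the completion of $\cH_{\le m}$ in the norm $\|\nabla\cdot\|$.

\begin{lm}\label{trunc}
For $w\in\cH_{n_*}$, $s\ge0$, $\la\ge0$ and $m\ge n_*$,
\begin{gather}
\|\cN^s\nabla(\la-L_m)^{-1}w\|\le C_s\|w\|_{-1},\label{num1}\\
\int_0^\infty\|\cN^s\nabla e^{tL_m}w\|^2dt\le C_s\|w\|^2.\label{num2}
\end{gather}
The limit $P_tw:=\lim_{m\to\infty}e^{tL_m}w$ exists, and
\begin{equation}\label{num3}
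\sup_{t\ge0}\|P_tw-e^{tL_m}w\|\le C_sm^{-s}\|w\| .
\end{equation}
\end{lm}

\begin{proof}
Put $h_n:=(n+n_1)^s$ and $h:=h_{\cN}$. Then $h_{n+1}^2-h_n^2\le C_sh_nh_{n+1}/(n+n_1)$. By \eqref{graded},
\[
\lb h^2f,(A_+-A_+^*)f\rb=\sum_n(h_{n+1}^2-h_n^2)\lb f_{n+1},A_+f_n\rb\le\frac{C_s}{\sqrt{n_1}}\|h\nabla f\|^2 .
\]
For $n_1$ large, depending on $s$, we get $\lb h^2f,L_mf\rb\le-\frac{\nu_0}2\|h\nabla f\|^2$. This implies \eqref{num1} and \eqref{num2}.

For $m'>m$ the difference $y_t:=e^{tL_{m'}}w-e^{tL_m}w$ solves $\dot y=L_{m'}y+A_+(e^{tL_m}w)_m$. Therefore $\|y_t\|^2\le C\int_0^\infty\|A_+(e^{t'L_m}w)_m\|_{-1}^2dt'$. Now \eqref{num3} follows from \eqref{graded} and \eqref{num2}.
\end{proof}

\begin{lm}\label{vol}
The limits $Z(t)$ and $G(t)$ exist. They equal $\sum_a\lb V^a,P_tV^a\rb$ and $\lb\sigma^{12},P_t\sigma^{12}\rb$, computed in the tracer and the stress case respectively.
\end{lm}

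\begin{proof}
Estimates \eqref{graded} and \eqref{num2} hold on the torus uniformly in $\Lambda$. Let $P^\Lambda_t$ be the Markov semigroup, a contraction in $L^2$. It\^o's formula for the polynomial $e^{tL_m}v$ gives
\[
P^\Lambda_tv-e^{tL_m}v=\int_0^tP^\Lambda_{t-t'}A_+(e^{t'L_m}v)_m\,dt'.
\]
The norm of the right hand side is at most $C\sqrt t/m$. It is thus enough to let $\Lambda\to\infty$ in $\lb v,e^{tL_m}v\rb$ for fixed $m$. As $L_m$ is bounded uniformly in $\Lambda$, it is enough to do so in each moment $\lb v,L_m^jv\rb$. Such a moment is a finite sum of Riemann sums over bounded sets. The summands are products of polynomials and of factors $\hat\rho(\ell)$, $\Pi(\ell)$, where $\ell$ is a nonzero linear form in the summation variables. They are bounded and almost everywhere continuous, so the sums converge to the corresponding integrals.
\end{proof}

\subsection{The macroscopic evolution}\label{sec-macro}

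Suppose that $w\in\cH_{n_*}$ and $0<\|w\|_{-1}<\infty$. Let $\phi_m^\la:=(\la-L_m)^{-1}w$. For $m'>m$ we have
\[
(\la-L_{m'})(\phi^\la_{m'}-\phi^\la_m)=A_+(\phi^\la_m)_m .
\]
By \eqref{graded} and \eqref{num1}, $\phi_m^\la$ converges as $m\to\infty$ in the norm $\|\nabla\cdot\|$, uniformly in $\la\ge0$. We denote the limit for $\la=0$ by $(-L)^{-1}w$. All its norms $\|\cN^s\nabla\cdot\|$ are finite. For fixed $m$ the quantities $\|\nabla\phi^\la_m\|$ and $\la\|\phi_m^\la\|^2$ are bounded, so $\phi_m^\la\to\phi_m^0$ weakly as $\la\to0$. Consequently
\begin{equation}\label{abel}
\begin{split}
\lim_{\la\to0+}\int_0^\infty e^{-\la t}\lb w,P_tw\rb dt&=\lb w,(-L)^{-1}w\rb\\
&=\nu_0\|\nabla(-L)^{-1}w\|^2>0 .
\end{split}
\end{equation}

Let $\psi_\infty^a:=(-L)^{-1}V^a$ in the tracer case and $\chi_\infty^{ab}:=(-L)^{-1}\sigma^{ab}$ in the stress case. Both generators commute with the orthogonal group. So there are constants $D$, $\nu$, $\nu'$ such that
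\begin{equation}\label{iso}
\begin{split}
\lb V^b,\psi^a_\infty\rb&=D\delta_{ab},\\
\lb\sigma^{ce},\chi^{ab}_\infty\rb&=(\nu-\nu_0)(\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc})+\nu'\delta_{ab}\delta_{ce}.
\end{split}
\end{equation}
For the moment we take \eqref{iso} as the definition of $D$ and $\nu$. By \eqref{abel}, $D>0$ and $\nu>\nu_0$. The macroscopic generator is
\[
\bar L:=\nu\Delta+D\,\sT_a\sT_a .
\]
In the stress case $\sT=0$. On $\cH_{n_*}$ the symbol of $\bar L$ is $-(\nu+D)|k|^2$ in the tracer case and $-2\nu|k|^2$ in the stress case.

\begin{thm}\label{semi}
In both cases $\lim_{t\to\infty}t^{3/4}\|P_tv-e^{t\bar L}v\|=0$.
\end{thm}

This implies the results of Section \ref{sec-res}. Indeed, \eqref{J} gives $\lb v,P_{2t}v\rb=\lb JP_tv,P_tv\rb$, and $\|e^{t\bar L}v\|\le Ct^{-3/4}$. Hence $\lb v,P_tv\rb=\lb v,e^{t\bar L}v\rb+o(t^{-3/2})$. By Lemma \ref{vol} this means that
\begin{align*}
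Z(t)&=\int\hat\rho^2\,(\operatorname{tr}\Pi)\,e^{-(\nu+D)|k|^2t}dk+o(t^{-3/2}),\\
G(t)&=\int\hat\rho^4\,(\Pi_{11}\Pi_{22}+\Pi_{12}^2)\,e^{-2\nu|k|^2t}dk+o(t^{-3/2}).
\end{align*}
We have $\operatorname{tr}\Pi=2$, and the spherical average of $\Pi_{11}\Pi_{22}+\Pi_{12}^2$ is $1-\frac23+\frac2{15}=\frac7{15}$. This gives \eqref{tails}. In particular $Z$ and $G$ are integrable, and then \eqref{abel} shows that \eqref{iso} agrees with \eqref{gkf}.

\section{Proof of Theorem \ref{semi}}\label{sec-main}

For $p\ge2$ we define a weight on configurations of $n$ points:
\begin{equation}\label{R}
R^p:=\begin{cases}\sum_i\lb x_i\rb^p&\text{in the tracer case},\\[2pt]
\sum_{i<j}\lb x_i-x_j\rb^p&\text{in the stress case}.\end{cases}
\end{equation}
In both cases $R=\lb x\rb$ for $n=n_*$. Put $\kappa_n:=1$ in the tracer case and $\kappa_n:=n^{1/p}$ in the stress case.

Let $\cY_m:=\{f\in\cH_{\le m}:\|Rf\|<\infty\}$. Its norm is equivalent to the $H^1$ norm of $\hat f$. In Fourier variables $L$ is built from linear substitutions, integrations over a ball, smooth multipliers and the multipliers $\Pi(k_i)$. The last ones are bounded on $H^1$ by \eqref{HS}. Thus $L$ is bounded from $\cY_m$ to $\cY_{m+1}$. Also $\|R\nabla f\|<\infty$ on $\cY_m$, and
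\begin{equation}\label{hardy}
\kappa_n\,n^{1/2+1/p}\|f_n\|\le2\|R\nabla f_n\| .
\end{equation}
To see this, recall that on $\R^N$ an integration by parts gives $\frac N2\|h\|\le\||x|\nabla h\|$. In the tracer case take $N=3n$ and use $|x|^2\le n^{1-2/p}R^2$. In the stress case work on $\{\sum x_i=0\}$. There $N=3(n-1)$ and $|x|^2=n^{-1}\sum_{i<j}|x_i-x_j|^2\le n^{1-4/p}R^2$.

The two main ingredients of the proof are the following.

\begin{thm}\label{weighted}
There exist $p\ge2$, $n_0$ and $C$ such that, for all $m$ and $\phi\in\cY_m$,
\begin{equation}\label{garding}
\lb R\phi,RL\phi\rb\le-\frac{\nu_0}2\|R\nabla\phi\|^2+C\|\phi_{\le n_0}\|^2+C\|\cN^{10}\nabla\phi\|^2 .
\end{equation}
\end{thm}

The proof is given in Section \ref{sec-w}. Elsewhere $p$ has the value provided by this theorem.

\begin{thm}\label{corr}
Fix $n\ge n_*$ and $\delta>0$. There exist $\eps_0>0$, $B\le\delta/\eps_0$, an integer $m_0$ and a linear map $\cC:\cH_n\to\bigoplus_{n<j<m_0}\cH_j$ with the following property. If $f\in\cH_n$ and $\hat f$ is supported in $\{E\le\eps_0^2\}$, then $\|\cC f\|\le\delta\|f\|$ and
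\[
L(f+\cC f)=\bar Lf+e_1+e_2+e_3,
\]
where
\begin{gather}
\|e_1\|_{-1}\le\delta\|\nabla f\|,\qquad\|e_2\|_{-1}\le B\|\Delta f\|,\qquad\|e_3\|\le\delta\|\Delta f\|,\label{err}\\
|\lb g,e_1\rb|\le\delta\|\Delta f\|\,\|R\nabla g\|\qquad\text{for }g\in\textstyle\bigcup_m\cY_m.\label{errw}
\end{gather}
\end{thm}

The proof is given in Section \ref{sec-c}.

\subsection{The Laplace transform away from the macroscopic modes}

For $w\in\cH_{n_*}$ let
\[
[w]:=\|\lb x\rb^2w\|+\|\Delta^{-1}w\| .
\]
This is finite when $\hat w$ is smooth and vanishes near the origin. Note that $\|w\|_{-1}\le C[w]$.

\begin{prop}\label{laplace}
There exist $m_1$ and $C$ such that
\[
\|(\la-L_m)^{-1}w\|\le C[w],\qquad\la>0,\ m\ge m_1 .
\]
\end{prop}

\begin{proof}
We first check that $\la-L_m$ is invertible on $\cY_m$. This is clear for large $\la$. If $\phi\in\cY_m$ and $w'=(\la-L_m)\phi$, then $\la\|\phi\|\le\|w'\|$, and \eqref{garding} gives
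\[
\la\|R\phi\|^2\le\|R\phi\|\|Rw'\|+C_m\|\phi\|^2 .
\]
So $\|R\phi\|$ is bounded by a multiple of $\|Rw'\|$, locally uniformly in $\la>0$. The method of continuity gives invertibility for all $\la>0$.

Now let $[w]<\infty$ and $\phi:=(\la-L_m)^{-1}w\in\cY_m$. We pair the equation with $R^2\phi$. Using \eqref{garding}, \eqref{num1} and $|\lb R^2\phi,w\rb|\le\|\phi_{n_*}\|[w]$, we obtain
\begin{equation}\label{cacc}
\|R\nabla\phi\|\le C\|\phi_{\le n_0}\|+C[w].
\end{equation}

Fix $n\le n_0$ and $\delta>0$, and apply Theorem \ref{corr}. By \eqref{J}, $\phi':=J\phi$ solves $(\la-L_m^*)\phi'=w$. Let $g$ be the part of $\phi'_n$ with $E\le\eps_0^2$, and put $f:=(\la-\bar L)^{-1}g$. Then
\[
\la\|f\|\le\|g\|,\qquad\nu\|\Delta f\|\le\|g\|.
\]
The element $\cC f$ is orthogonal to $w$. Hence, for $m\ge m_0$,
\begin{align*}
\lb w,f\rb&=\lb\phi',(\la-L)(f+\cC f)\rb\\
&=\|g\|^2+\la\lb\phi',\cC f\rb-\lb\phi',e_1+e_2+e_3\rb .
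\end{align*}
We bound $\lb w,f\rb$ by $\|\Delta^{-1}w\|\|\Delta f\|$ and use \eqref{errw} for $e_1$. This gives
\[
\|g\|\le C\big([w]+\delta\|\phi\|+\delta\|R\nabla\phi\|+B\|\nabla\phi\|\big).
\]
In addition $\|\phi'_n-g\|\le\|\nabla\phi\|/\eps_0$. Since $\|\nabla\phi\|\le C[w]$, and $\|\phi\|\le2\|R\nabla\phi\|$ by \eqref{hardy}, we conclude that
\[
\|\phi_n\|\le C\delta\|R\nabla\phi\|+C_{n,\delta}[w],
\]
where $C$ does not depend on $\delta$. Sum over $n\le n_0$ and substitute into \eqref{cacc}. For a sufficiently small fixed $\delta$ we get $\|R\nabla\phi\|\le C[w]$, and so $\|\phi\|\le C[w]$.
\end{proof}

We now return to the time variable. By \eqref{graded}, the numerical range of the complexification of $-L_m$ lies in a sector $|\arg z|\le\pi/2-2\omega$ with $\omega\ge1/(C\sqrt m)$. On the rays $\arg z=\pm(\pi/2+\omega)$ we then have $\|z(z-L_m)^{-1}\|\le1/\sin\omega$. Integrating $ze^{tz}(z-L_m)^{-1}$ along these rays we get $\|L_me^{tL_m}\|\le Cm/t$. Write
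\[
e^{tL_m}w=(\la-L_m)e^{tL_m}(\la-L_m)^{-1}w,\qquad\la=1/t .
\]
Proposition \ref{laplace} and \eqref{num3} yield
\begin{equation}\label{micro}
\|P_tw\|\le C\Big(\frac mt[w]+m^{-7}\|w\|\Big),\qquad m\ge m_1 .
\end{equation}

\subsection{The macroscopic modes}

\begin{prop}\label{macro}
For every $\delta>0$ there is $\eps_0>0$ such that, if $\eps\le\eps_0$, $w\in\cH_{n_*}$ and $\hat w$ is supported in $\{E\le\eps^2\}$, then
\[
\|P_tw-e^{t\bar L}w\|\le C\delta(1+\eps^2t)\|w\| .
\]
\end{prop}

\begin{proof}
Apply Theorem \ref{corr} to $f_t:=e^{t\bar L}w$. For $m\ge m_0$ the function $y_t:=e^{tL_m}w-f_t-\cC f_t$ satisfies $\|y_0\|\le\delta\|w\|$ and
\[
\dot y=L_my+e_1+e_2+e_3-\cC\bar Lf_t .
\]
Here $\|e_1+e_2\|_{-1}\le2\delta\|\nabla f_t\|$ and $\|e_3-\cC\bar Lf_t\|\le C\delta\eps^2\|w\|$. Therefore
\[
\frac d{dt}\|y_t\|^2\le C\delta^2\|\nabla f_t\|^2+C\delta\eps^2\|w\|\|y_t\| .
\]
Since $\int_0^\infty\|\nabla f_t\|^2dt\le\|w\|^2/(2\nu)$, we get $\|y_t\|\le C\delta(1+\eps^2t)\|w\|$. It remains to use $\|\cC f_t\|\le\delta\|w\|$ and let $m\to\infty$.
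\end{proof}

\subsection*{The end of the proof of Theorem \ref{semi}}

Take a smooth radial function $\vartheta$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Define $\hat w_j(k):=\vartheta(2^jk)\hat v(k)$ and $v_j:=w_j-w_{j+1}$, so that $w_0=v$. The function $\hat v$ is the product of a smooth function and one that is homogeneous of degree zero and smooth for $k\neq0$. Thus
\[
\|w_j\|+\|v_j\|\le C2^{-3j/2},\qquad[v_j]\le C2^{j/2}.
\]
For $4^j\le t$ use \eqref{micro} with $m=\lceil m_1(t/4^j)^{1/8}\rceil$. We get
\[
\|P_tv_j\|\le C2^{-3j/2}(4^j/t)^{7/8}=C2^{j/4}t^{-7/8}.
\]
The same bound holds for $e^{t\bar L}v_j$, which decays exponentially in $t/4^j$.

Fix $\varsigma\in(0,1)$, and for large $t$ choose $j$ with $\varsigma\sqrt t/2<2^j\le\varsigma\sqrt t$. Summing the previous bound over the indices smaller than $j$ gives
\[
\|(P_t-e^{t\bar L})(v-w_j)\|\le C\varsigma^{1/4}t^{-3/4}.
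\]
On the other hand $\|w_j\|\le C\varsigma^{-3/2}t^{-3/4}$, and $\hat w_j$ is supported in $\{E\le32/(\varsigma^2t)\}$. By Proposition \ref{macro}, $t^{3/4}\|(P_t-e^{t\bar L})w_j\|\to0$ as $t\to\infty$. Letting $\varsigma\to0$ completes the proof.\qed

\section{Proof of Theorem \ref{weighted}}\label{sec-w}

The choice of $p$ balances two requirements. It must be large, so that $R$ changes little when one point splits into two. It must be finite, so that \eqref{hardy} beats the factor $\sqrt n$ in \eqref{graded}. Until $p$ is chosen at the end of the section, all constants are independent of it.

We have
\begin{align*}
\lb R\phi,R(A_+-A_+^*)\phi\rb&=\sum_n\Xi_n,\\
\Xi_n&:=\lb R^2\phi_{n+1},A_+\phi_n\rb-\lb A_+^*\phi_{n+1},R^2\phi_n\rb .
\end{align*}
Fix $n$ and write $f:=\phi_n$, $g:=\phi_{n+1}$, $\kappa:=\kappa_n$, and
\[
\alpha:=\|f\|+\|g\|,\quad\beta:=\|R\nabla f\|+\|R\nabla g\|,\quad\gamma:=\|\nabla f\|+\|\nabla g\| .
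\]
Then $\gamma\le\beta$, $\kappa\alpha\le2\beta$ and $1\le\kappa^2\le n$. We shall prove that
\begin{equation}\label{Xi}
|\Xi_n|\le C\Big(\frac{\beta^2}p+\kappa\sqrt n\,\alpha\beta+n^{5/2}\gamma^{1/4}\beta^{7/4}\Big).
\end{equation}
The estimates below also show that the integrals obtained by inserting the weights in \eqref{Afl} and \eqref{Atr} converge.

\subsection{Properties of the weight}

Let $\theta_iR^p$ be the sum of the terms of \eqref{R} that contain $x_i$. In degrees $n$ and $n+1$ there are at most $\kappa^p$ such terms. Using H\"older's inequality we get
\begin{equation}\label{theta}
\theta_i\le1,\qquad\sum_i\theta_i\le2,\qquad|\nabla_iR|\le\kappa\theta_i^{1-1/p}\le\kappa\theta_i^{1/2}.
\end{equation}

Denote the variables of $g$ by $(x,y,Y)$ and those of $f$ by $(z,Y)$. In the stress case $Y$ is not empty, and we fix one of its points at the origin. We keep the letter $R$ for $R(x,y,Y)$ and put $r:=R(z,Y)$. For fixed $Y$ the function $r$ is $\kappa$-Lipschitz, and
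\begin{equation}\label{r}
r(z)\ge\lb z\rb,\qquad r(z')\le(1+|z-z'|)\,r(z).
\end{equation}
Let $z_0$ minimize $r$, and let $\ell$ be the number of terms of $r^p$ that contain $z$. By Minkowski's inequality,
\[
r(z)-r(z_0)\le\ell^{1/p}|z-z_0|\le2r(z).
\]
Thus $r^2$ is comparable, with absolute constants, to $r(z_0)^2+\ell^{2/p}|z-z_0|^2$, a weight of the type \eqref{CZ}.

Next we compare $R$ and $r$. Let $\mu(z)^p$ be the sum of the $\ell$ terms above, and
\[
Q:=\mu(y)^pR^{1-p},\qquad d:=1+|z-x|+|z-y| .
\]
By \eqref{theta},
\begin{equation}\label{Q}
Q\le\theta_2R,\qquad|\nabla_xQ|\le p\kappa\theta_2\theta_1^{1/2},\qquad|\nabla_yQ|\le2p\kappa .
\end{equation}

\begin{lm}
For all $x,y,z,Y$ we have $r\le R+\kappa d$ and
\begin{equation}\label{point}
|R^2-r^2|\le\frac6p\,rQ+C\kappa\,rd+\kappa^2r^{-1/4}d^{5/4}R .
\end{equation}
\end{lm}

\begin{proof}
Let $\bar R$ and $\bar Q$ be the values of $R$ and $Q$ at $x=y=z$. Then $|R-\bar R|\le\kappa d$ and $\bar Q\le Q+2p\kappa d$. Moreover
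\[
r^p\le\bar R^p\le r^p+\mu(z)^p+1\le3r^p .
\]
This gives the first claim. By the concavity of $t\mapsto t^{2/p}$,
\[
0\le\bar R^2-r^2\le\frac2p\,r^{2-p}(\mu(z)^p+1)\le\frac6p\,r\bar Q+1\le\frac6p\,rQ+13\kappa rd .
\]
Finally $|R^2-\bar R^2|\le\kappa d(R+2r)$. If $\kappa d\le r$, then $R\le3r$. Otherwise $\kappa dR\le(\kappa d)^{5/4}r^{-1/4}R$.
\end{proof}

\subsection{Three integral operators}

For $h(x,y)\ge0$ let
\[
I_sh(z):=\iint_{|z-y|\le|z-x|}\lb z-x\rb^{-3}\lb z-y\rb^{-3}d^s\,h(x,y)\,dx\,dy .
\]

\begin{lm}\label{I}
For $h\in H^1(\R^6)$ we have, in the $L^2$ norms,
\begin{gather*}
\|I_0h\|\le C\|\nabla_xh\|,\qquad\|I_1h\|\le C\|h\|^{3/4}\|\nabla_xh\|^{1/4},\\
\big\||z|^{-1}I_{5/4}h\big\|\le C\|\nabla_yh\| .
\end{gather*}
\end{lm}

\begin{proof}
On the domain of integration the kernel is at most
\[
C\lb z-x\rb^{s-23/8}\lb z-y\rb^{-25/8}.
\]
Let $(s,q)$ be $(0,6)$, $(1,12/5)$ or $(5/4,2)$. In each case the first factor belongs to the dual of $L^q(\R^3)$. Hence $I_sh$ is bounded by the convolution of an integrable function with $y\mapsto\|h(\cdot,y)\|_{L^q}$. The first two claims follow from Young's inequality and the Sobolev inequalities in \eqref{HS}. For the third, apply Hardy's inequality to the convolution and use $|\nabla_y\|h(\cdot,y)\|_{L^2}|\le\|\nabla_yh(\cdot,y)\|_{L^2}$.
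\end{proof}

We use these bounds for fixed $Y$ and then integrate in $Y$. The kernels are symmetric, so we may average over the choice of the distinguished variables. With \eqref{theta} and \eqref{Q} this gives
\begin{equation}\label{sym}
\begin{split}
\|\nabla_x(R|g|)\|+\|\nabla_y(R|g|)\|+\|r\nabla_zf\|&\le Cn^{-1/2}\beta,\\
\big\||\nabla_zr|f\big\|&\le C\kappa n^{-1/2}\alpha,\\
\|\nabla_x(Q|g|)\|&\le Cn^{-1}(\beta+p\kappa\alpha).
\end{split}
\end{equation}
The last line gains an extra $n^{-1/2}$ because two variables are distinguished:
\[
\|\theta_2R\nabla_1g\|^2=\frac1{n(n+1)}\sum_{i\ne j}\|\theta_jR\nabla_ig\|^2\le\frac{2\beta^2}{n^2},
\]
and in the same way $\|\theta_2\theta_1^{1/2}g\|\le2\alpha/n$.

\subsection{The convection term}

By \eqref{Afl}, the contribution of $A^\fl$ to $\Xi_n$ is $n\sqrt{n+1}\,(U_1-U_2)$, where
\begin{align*}
U_1&:=\int\big[\Gamma(R^2g)-r^2\Gamma g\big]\cdot\nabla_zK*f,\\
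U_2&:=\int\Gamma g\cdot H,\qquad H:=\nabla_zK*(r^2f)-r^2\nabla_zK*f .
\end{align*}

From \eqref{Kdecay}, \eqref{point} and the symmetry in $x,y$ we get
\[
|\Gamma(R^2g)-r^2\Gamma g|\le C\Big(\frac rpI_0(Q|g|)+\kappa rI_1|g|+\kappa^2r^{-1/4}I_{5/4}(R|g|)\Big).
\]
Since $f$ is divergence-free, $K*f=\rho*f$. By \eqref{r}, \eqref{sym} and H\"older's inequality,
\[
\|r\nabla_zK*f\|\le Cn^{-1/2}\beta,\qquad\|r^{3/4}\nabla_zK*f\|\le C\gamma^{1/4}\beta^{3/4}.
\]
We use the first bound with $I_0$ and $I_1$. With $I_{5/4}$ we use the second one and $r^{-1/4}\le r^{3/4}|z|^{-1}$. Lemma \ref{I} and \eqref{sym} yield
\begin{equation}\label{U1}
|U_1|\le Cn^{-3/2}\Big(\frac{\beta^2}p+\kappa\alpha\beta\Big)+C\kappa^2\gamma^{1/4}\beta^{7/4}.
\end{equation}

We turn to $U_2$. Since $r\le R+\kappa d$,
\[
\|r\Gamma g\|\le C\|I_0(R|g|)\|+C\kappa\big\|I_1|g|\big\|\le C\big(n^{-1/2}\beta+\kappa\gamma^{1/4}\beta^{3/4}\big).
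\]
Using $\operatorname{div}_zf=0$ again, we can write
\begin{align*}
H={}&\big[\rho*(r^2\nabla_zf)-r^2\rho*\nabla_zf\big]\\
&+2\rho*(r\nabla_zr\otimes f)-2\rho*\nabla_z^2\Delta_z^{-1}(r\nabla_zr\cdot f).
\end{align*}
We estimate $H$ in $L^2(r^{-2})$. The bracket has norm at most $C\kappa\gamma$, because
\[
|r(z')^2-r(z)^2|\le\kappa|z-z'|(2+|z-z'|)\,r(z).
\]
The operators $\rho*$ and $\nabla_z^2\Delta_z^{-1}$ are bounded on this space uniformly in $Y$, by \eqref{r} and \eqref{CZ}. So \eqref{sym} gives $\|r^{-1}H\|\le C\kappa(\gamma+n^{-1/2}\alpha)$, and
\begin{equation}\label{U2}
|U_2|\le C\kappa n^{-1}\alpha\beta+C\kappa^2\gamma^{1/4}\beta^{7/4}.
\end{equation}
By \eqref{U1} and \eqref{U2}, the contribution of $A^\fl$ satisfies \eqref{Xi}.

\subsection{The motion of the particle}

This term occurs only in the tracer case. Now denote the variables of $g$ by $(y,Y)$ with $Y=(x_1,\dots,x_n)$, and put $R:=R(y,Y)$, $r:=R(Y)$. By \eqref{Atr}, the contribution of $A^\tr$ to $\Xi_n$ is
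\[
\sqrt{n+1}\int\Gamma_0\big((R^2-r^2)g\big)^a\cdot\sT_af-2\sqrt{n+1}\int r(\Gamma_0g)^a\cdot(\sT_ar)f .
\]
We have $|\sT r|\le\sqrt{2n}$. Since $r\le R$ and $K\in L^{6/5}$,
\[
\|r\Gamma_0g\|\le C\|\nabla_y(R|g|)\|\le Cn^{-1/2}\beta .
\]
So the second term is bounded by $C\sqrt n\,\alpha\beta$.

In the first term $0\le R^2-r^2\le\lb y\rb^2\le\lb y\rb R$. Therefore
\[
\big|\Gamma_0\big((R^2-r^2)g\big)\big|\le C\int\lb y\rb^{-2}R|g|\,dy .
\]
For $\lb y\rb\le r$ we use $\lb y\rb^{-2}\le r^{3/4}\lb y\rb^{-11/4}$, and $\lb y\rb^{-11/4}\in L^{6/5}$. On $\{\lb y\rb>r\}$ the $L^2$ norm of $\lb y\rb^{-2}$ is at most $Cr^{-1/2}\le Cr^{3/4}|x_1|^{-1}$. Sobolev's inequality in $y$ and Hardy's inequality in $x_1$ give
\[
\big\|r^{-3/4}\Gamma_0\big((R^2-r^2)g\big)\big\|\le C\beta .
\]
Also $\|r^{3/4}\sT f\|\le\sqrt n\,\gamma^{1/4}\beta^{3/4}$. So the first term is bounded by $Cn\gamma^{1/4}\beta^{7/4}$. This completes the proof of \eqref{Xi}.

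\subsection{Summation over the degree}

An integration by parts and \eqref{theta} give
\[
\lb Rf,R\Delta f\rb\le-\|R\nabla f\|^2+C\kappa\alpha\beta .
\]
Restore the index $n$ in $\alpha,\beta,\gamma$ and note that $\sum_n\beta_n^2\le4\|R\nabla\phi\|^2$. It suffices to bound each of the three terms in \eqref{Xi} by $\nu_0\beta_n^2/24$, up to the errors allowed in \eqref{garding}.

For the first term we fix $p$ large enough. By \eqref{hardy}, $\kappa_n\sqrt n\,\alpha_n\le2n^{-1/p}\beta_n$. This settles the second term for $n\ge n_0$, if $n_0$ is large. For $n<n_0$ Young's inequality bounds it with the error $C_{n_0}\alpha_n^2$. For the third term Young's inequality leaves the error $Cn^{20}\gamma_n^2$. Summing over $n$ we obtain \eqref{garding}.\qed

\section{Proof of Theorem \ref{corr}}\label{sec-c}

\subsection{The correctors}

For $h\in\cF_1$ let $\partial_h$ be the derivative of an observable in the direction of the kernel of $h$. Multiplication by $h$ equals $h\diamond{}+\partial_h$. Given regular elements $\chi=(\chi^{ab})$ and $\psi=(\psi^a)$ of $\cF$, define
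\[
\sM_\chi f:=\int\tau_z\chi^{ab}\diamond\partial_{z^a}\big(\partial_{\tau_zV^b}f\big)\,dz,\qquad\sN_\psi f:=\psi^a\diamond\sT_af .
\]
In this notation $A_+^\fl=\sM_\sigma$ and $A_+^\tr=\sN_V$. In the stress case all terms containing $\sN$, $\psi$ or $A^\tr$ are to be omitted in what follows.

Let $f\in\cH_n$. Up to symmetrization, and a combinatorial factor not exceeding $C_nj^{n/2}$, the Fourier kernels of $\sM_{\chi_j}f$ and $\sN_{\psi_j}f$ are
\begin{align}
&\hat\chi^{ab}_j(q_1,\dots,q_j)\,ik_1^a\hat\rho(k_1)\hat f^b(k_1,k_2,\dots,k_n),\qquad k_1:=\textstyle\sum_lq_l,\label{Mk}\\
&-\hat\psi^a_j(q_1,\dots,q_j)\,i(k_1+\dots+k_n)^a\hat f(k_1,\dots,k_n).\label{Nk}
\end{align}
We call the variables $q_l$ \emph{new}. The variables $k_2,\dots,k_n$ in \eqref{Mk} and $k_1,\dots,k_n$ in \eqref{Nk} are called \emph{old}.

Regular elements are dense in $\cF$, and their restrictions are dense in $\cG$, for each norm $\|\cN^s\nabla\cdot\|$. Indeed, it suffices to symmetrize and project continuous kernels with compact support in $\{\max|k_i|<1\}$. By \eqref{graded},
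\[
\|\cN^sLh\|_{-1}\le C_s\|\cN^{s+1/2}\nabla h\| .
\]
Given $\delta'>0$, we can therefore approximate $\psi_\infty$ and $\chi_\infty$ of Section \ref{sec-macro} by regular $\psi$ and $\chi$, with $\chi_1=0$, so that the following two properties hold. First, the identities \eqref{iso} are satisfied by $\psi$ and $\chi$ with errors at most $\delta'$. Second,
\begin{equation}\label{resid}
\|\cN^{n/2}\xi\|_{-1}\le\delta'\ \text{ in }\cF,\qquad\|\cN^{n/2}\zeta\|_{-1}\le\delta'\ \text{ in }\cG,
\end{equation}
where $\xi:=(L^\fl+A^\tr)\psi+V$ and $\zeta:=\sum_{j\ge2}(L^\fl\chi+\sigma)_j$. Both $\xi$ and $\zeta$ are regular, as one sees from \eqref{Mk}, \eqref{Nk} and dominated convergence. We put
\[
\cC:=\sM_\chi+\sN_\psi .
\]

Suppose that $\hat f$ is supported in $\{E\le\eps^2\}$, $\eps\le1$. Below $C'$ denotes constants that may depend on $n,\chi,\psi$, but not on $\eps$ or $f$. From \eqref{Mk} and \eqref{Nk}, $\|\cC f\|\le C'\eps\|f\|$.

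\subsection{The remainder terms}

The operators $\Delta$, $\sT$, $\partial_h$ and $A_+^\fl$ are derivations of the Wick product. The operator $(A_+^\fl)^*$ is a sum over pairs of variables. It merges two wave vectors into their sum and integrates over their difference, with a bounded coefficient. Finally $A^\tr=(V^b\diamond{}+\partial_{V^b})\sT_b$. Collecting the terms that act only on the new variables, we find
\begin{equation}\label{expand}
\begin{split}
L(f+\cC f)={}&\nu_0\Delta f+\sM_{(L^\fl\chi)_1}f+\lb V^b,\psi^a\rb\sT_a\sT_bf\\
&+\sM_\zeta f+\sN_\xi f+e'+e'' .
\end{split}
\end{equation}

The remainder $e'$ consists of:
\begin{enumerate}
\item $-A_+^*f$;
\item the terms of $-(A_+^\fl)^*\cC f$ in which an old variable is merged with another variable;
\item $\partial_{V^b}\sT_b\sM_\chi f$, and the terms of $\partial_{V^b}\sT_b\sN_\psi f$ in which $\partial_{V^b}$ removes an old variable.
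\end{enumerate}
In each of these finitely many terms an argument of $\hat f$ is integrated out. Up to a permutation, the kernel is bounded by
\[
C'\int(E^{1/2}|\hat f|)(k,\ell_2,\dots)\,dk\quad\text{or}\quad C'\int(E^{1/2}|\hat f|)(k,\ell_2-k,\ell_3,\dots)\,dk .
\]
Here the $\ell_i$ are sums over disjoint groups of the variables of the kernel, all of which lie in the unit ball. We apply the Cauchy--Schwarz inequality, using $E^{-1}\le|k|^{-2}$ and $\int_{|k|\le\eps}|k|^{-2}dk\le C\eps$. This gives
\begin{equation}\label{e'}
\|e'\|\le C'\eps^{1/2}\|\Delta f\| .
\end{equation}

The remainder $e''$ consists of all the other terms, namely:
\begin{enumerate}
\item those in which $\nu_0\Delta$ or $A_+^\fl$ acts on an old variable of $\cC f$;
\item $V^b\diamond\sM_\chi\sT_bf$;
\item $\big(V^b\diamond\psi^a+\partial_{V^b}\psi^a-\lb V^b,\psi^a\rb\big)\diamond\sT_a\sT_bf$.
\end{enumerate}
Their kernels are bounded by $C'(E|\hat f|)(\ell_1,\dots,\ell_n)$, with $\ell_i$ as above. All of them have degree greater than $n$. So at least one variable $q$ remains free when the $\ell_i$ are fixed, and the weight in the norm $\|\cdot\|_{-1}^2$ is at most $|q|^{-2}$. Hence
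\begin{equation}\label{e''}
\|e''\|_{-1}\le C'\|\Delta f\| .
\end{equation}

\subsection{The macroscopic generator}

Denote by $\lb\cdot,\cdot\rb_k$ and $\|\cdot\|_{-1,k}$ the scalar product and the $H^{-1}$ norm of regular Fourier kernels restricted to $\sum q_l=k$. For $k=0$ these are the ones of $\cG$. In each degree $j\ge2$ both are continuous at $k=0$. To check this, write $q_l=q_l'+k/j$ and use dominated convergence. It applies because $\sum|q_l|^2\ge\sum|q_l'|^2$, and the inverse of the last sum is locally integrable on $\{\sum q'_l=0\}$.

The operator $\sM_{(L^\fl\chi)_1}$ is the sum, over the $n$ variables, of one and the same Fourier multiplier. We compute it on $h,h'\in\cF_1$:
\begin{align*}
\lb h',\sM_{(L^\fl\chi)_1}h\rb&=-\lb\sM_\sigma h',\sM_{\chi_2}h\rb\\
&=-\int\hat\rho(k)^2\,k^ck^a\,\lb\sigma^{ce},\chi^{ab}\rb_k\,\overline{\hat h'^{\,e}(k)}\,\hat h^b(k)\,dk .
\end{align*}
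The vectors $\hat h(k)$ and $\hat h'(k)$ are orthogonal to $k$. By \eqref{iso} and continuity, the multiplier differs from $-(\nu-\nu_0)|k|^2$ by at most $C\delta'|k|^2$ when $|k|$ is small. Thus, for small $\eps$, the first line on the right of \eqref{expand} equals $\bar Lf+e'''$, where
\begin{equation}\label{e'''}
\|e'''\|\le C_n\delta'\|\Delta f\| .
\end{equation}

\subsection{Proof of \eqref{err} and \eqref{errw}}

Put
\[
e_1:=\sM_\zeta f+\sN_\xi f,\qquad e_2:=e'',\qquad e_3:=e'+e''' .
\]
Let $s\in\{0,1\}$. By \eqref{Mk} and the Cauchy--Schwarz inequality,
\[
|\lb g,\sM_{\zeta_j}f\rb|\le C_nj^{n/2}\Big(\sup_{|k|\le\eps}\|\zeta_j\|_{-1,k}\Big)\big\||k_1|^{1+s}\hat f\big\|\,\big\||k_1|^{-s}\widehat{\nabla g}_{n+j-1}\big\| ,
\]
where $k_1=q_1+\dots+q_j$ in the last factor. For $s=0$ this factor is $\|\nabla g_{n+j-1}\|$. For $s=1$ we use Hardy's inequality in the \emph{Fourier} variable $q_1$:
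\[
\big\||q_1+\dots+q_j|^{-1}\widehat{\nabla g}_{n+j-1}\big\|\le2\big\||x_1|\nabla g_{n+j-1}\big\|\le2\|R\nabla g_{n+j-1}\| .
\]
In the stress case the position corresponding to the old variable $k_n$ is fixed at the origin here. Then $q_1,\dots,q_j$ are independent variables and $|x_1|\le R$.

The term $\sN_{\xi_j}f$ is estimated in the same way from \eqref{Nk}. We replace $k_1$ by $k_1+\dots+k_n$ and the supremum by $\|\xi_j\|_{-1}$, and use Hardy's inequality in the old variable $k_1$.

There are finitely many $j$. By \eqref{resid} and the continuity at $k=0$ we conclude that, for small $\eps$,
\[
|\lb g,e_1\rb|\le C_n\delta'\min\big\{\|\nabla f\|\|\nabla g\|,\ \|\Delta f\|\|R\nabla g\|\big\}.
\]
Choose $\delta'$ so that $C_n\delta'\le\delta/2$ here and in \eqref{e'''}. This fixes $\chi$, $\psi$, $m_0$ and $C'$. Let $B:=C'$, and take $\eps_0$ so small that the continuity estimates above apply and $C'\eps_0^{1/2}\le\delta/2$. Then $\|\cC f\|\le\delta\|f\|$, and the remaining assertions follow from \eqref{e'}--\eqref{e'''}.\qed

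\end{document}
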